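\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mfa}{\mathfrak{A}}
\newcommand{\mfm}{\mathfrak{M}}
\newcommand{\mfs}{\mathfrak{S}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\al}{\alpha}
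\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\res}{\!\restriction\!}

\begin{document}

\title{Normality of covariant sectors on spacelike cones\\ and the Gauss law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every factorial, Poincar\'e covariant positive energy representation of a local net on four-dimensional Minkowski space is quasi-equivalent to a vacuum representation on each spacelike cone. No mass gap and no phase space condition is assumed, and the vacuum is constructed in the proof. It follows that Lorentz symmetry is broken in every sector with a non-zero Gauss law charge, however strongly the asymptotic flux distribution fluctuates. The same holds for infravacua which absorb a cloud with a long-range tail.
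\end{abstract}

\section{Introduction}

The electric charge of a state can be read off from its field at arbitrarily large distances. Fr\"ohlich, Morchio and Strocchi \cite{FMS79} discovered that this feature is in conflict with a unitary action of Lorentz transformations in charged sectors. The model-independent proof of Buchholz \cite{Bu86} assumes that the scaled electromagnetic field has bounded fluctuations in each spacelike direction, so that the asymptotic flux distribution exists. The \emph{infravacua} of Kraus, Polley and Reents \cite{KPR77}, studied further in \cite{Ku98,CD19,BD21}, contain background radiation which makes these fluctuations diverge. One may therefore hope that a charged sector regains Poincar\'e covariance in front of a suitable background. Such covariance is a hypothesis of the scattering theory \cite{AD17}, which builds on the work of Buchholz and Roberts \cite{BR14}. The review \cite{DD23} presents this scenario as an alternative to the infraparticle picture.

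Behind this problem there is a structural question, going back to Borchers \cite{Bo65a,Bo65b}: on which regions must a positive energy representation agree with a vacuum representation? Biadasiewicz and Dybalski \cite{BD21} prove agreement on bounded regions for the Kraus-Polley-Reents representation. They also point out that the usual phase space condition is not expected to hold for unbounded regions. For such regions the main general result is due to Buchholz and Fredenhagen \cite{BF82}, and it requires an isolated mass shell. Without this assumption, even the weak convergence of states to a vacuum at spacelike infinity is delicate. It was obtained from timelike asymptotic abelianness in \cite{BW92} and from a phase space condition in \cite{Dy09}.

In this paper we show that locality, positivity of energy and Poincar\'e covariance alone force a sector to agree with a vacuum on every spacelike cone. In the remote part of the cone its states converge to the vacuum in norm. Thus a covariant sector has neither a Coulomb tail nor a background which could blur one, whatever the interaction may be. We do not obtain the stronger localization property of \cite{BF82}, which concerns the causal complement of a cone. Our result also makes no statement about normality on lightcones, or about the notion of covariance intrinsic to a lightcone from \cite{BR14}.

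The proof exploits the non-amenability of the Lorentz group. The images of a spacelike cone under a suitable free group $\Gamma$, generated by two boosts, are mutually spacelike. They all fit into an invariant region whose algebra becomes trivial at infinity. Far out in this region a normal state is therefore almost $\Gamma$-invariant. If it were known to be normal with respect to the vacuum, a spectral gap would force it to be close to the vacuum. This step is in the spirit of relative property (T) \cite{BHV08} and of rigidity results for Bernoulli actions \cite{Po08,VW18}. The main work is to dispense with the a priori normality. We replace it by two power law estimates, both derived from a double commutator inequality. This inequality is a relative of the gradient bounds of constructive field theory \cite{He76} and of the estimates in \cite{Bu90}. We combine it with averages over commuting copies of an observable near the lightcone, a device from \cite{Bu77}.

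Section~\ref{sec:results} states the main theorem and derives its consequences for charges and infravacua. In Section~\ref{sec:vacuum} we construct the vacuum. In Section~\ref{sec:criterion} we prove a criterion for two probability measures to be close. Its assumptions are checked in Section~\ref{sec:cones}, which completes the proof. Three auxiliary lemmas are collected in the Appendix.

\section{Covariant sectors of relativistic systems}\label{sec:results}

We write $x\cdot y$ for the Minkowski product of signature $(+,-,-,-)$, $|x|$ for the Euclidean norm, $B_r:=\{x\in\real^4 \,|\, |x|<r\}$, and $e_0,\dots,e_3$ for the standard basis. Let $\mco\mapsto\mfa(\mco)$ be an isotonous, local net of unital $C^*$-algebras over the open bounded subsets of $\real^4$, with global algebra $\mfa$. The proper orthochronous Poincar\'e group acts by automorphisms $\al_g$ such that $\al_g(\mfa(\mco))=\mfa(g\mco)$. For any set $\mathcal R\subset\real^4$, the $C^*$-algebra $\mfa(\mathcal R)$ is generated by all $\mfa(\mco)$ with $\mco\subset\mathcal R$.

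A representation $(\pi,\hil)$ is a \textbf{covariant positive energy representation} if $\al$ is implemented by a strongly continuous unitary representation $U$ of the covering group, and the translations $U(x)=\e^{\ii P\cdot x}$ have their spectrum in the closed forward lightcone $\overline V_+$. We set $\mfm(\mathcal R):=\pi(\mfa(\mathcal R))''$ and call $\pi$ \textbf{factorial} if $\mfm:=\pi(\mfa)''$ is a factor. A \textbf{vacuum state} is a pure, Poincar\'e invariant state whose GNS representation, with its canonical implementation of $\al$, is a covariant positive energy representation.

\begin{definition}
A compact set $K$ of spacelike vectors is \textbf{admissible} if there is a future-directed lightlike vector $\ell$ such that $\ell\cdot x>0$ for all $x\in K$. For $R>0$ we set $K^R:=\{\,\la x \,|\, x\in K,\ \la\geq R\,\}$.
\end{definition}

A \textbf{spacelike cone} is a translate of a set $\bigcup_{\la>0}\la\mco$, where $\mco$ is a double cone whose closure is spacelike to the origin. In this case $\overline{\mco}$ is admissible. Indeed, its lower vertex $y$ is spacelike, so $\ell\cdot y>0$ for some $\ell$, and $\overline\mco\subset y+\overline V_+$. Our main result is the following:

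\begin{theorem}\label{main}
Let $\pi$ be a factorial, covariant positive energy representation of $\mfa$. There is a unique vacuum state $\om_0$, with GNS representation $\pi_0$, such that:
\begin{enumerate}
\item[(a)] For every admissible $K$ and every $\pi$-normal state $\om$,
\begin{equation}\label{main-limit}
\lim_{R\to\infty}\big\|(\om-\om_0)\res\mfa(K^R)\big\|=0 .
\end{equation}
\item[(b)] For every spacelike cone $\mcC$, the restrictions of $\pi$ and $\pi_0$ to $\mfa(\mcC)$ are quasi-equivalent. They are unitarily equivalent if $\pi$ is irreducible.
\end{enumerate}
\end{theorem}

In particular, $\pi$ is automatically locally normal with respect to $\pi_0$. Hence $\om_0$ extends normally to each $\mfm(\mco)$, and (\ref{main-limit}) holds uniformly on these algebras for $\mco\subset K^R$. Lorentz covariance cannot be omitted: the Coulomb-like sectors of the massless scalar field have positive energy, but differ from the vacuum on spacelike cones \cite[Proposition~2.1]{Ku98}.

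We turn to the Gauss law. It says that the charge is the sum of the fluxes through the pieces of a large sphere. Since the fluxes are unbounded, we express this in terms of the unitaries they generate.

\begin{definition}\label{gauss-def}
Let $\pi$ be locally quasi-equivalent to the GNS representation of a vacuum state $\om_0$. We say that $\pi$ carries the \textbf{Gauss charge} $q\in\real$ relative to $\om_0$ if there are a unit vector $\Psi$, regions $\mco_1,\dots,\mco_n$ with admissible closures, and unitaries $W_{i,R}(t)\in\mfm(R\mco_i)$ such that, as $t\to0$,
\begin{align}
&\limsup_{R\to\infty}\big|\om_0(W_{i,R}(t))-1\big|=o(t),\qquad i=1,\dots,n,\label{gauss-one}\\
&\limsup_{R\to\infty}\big|\lan\Psi,W_{1,R}(t)\cdots W_{n,R}(t)\Psi\ran-\e^{\ii tq}\big|=o(t).\label{gauss-two}
\end{align}
\end{definition}

Note that nothing is required of the individual factors in the charged state $\Psi$.

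\begin{corollary}\label{gauss}
Let $\pi,\om_0$ be as in Theorem~\ref{main}. If $\pi$ carries the Gauss charge $q$ relative to $\om_0$, then $q=0$.
\end{corollary}

\begin{proof}
For any unitaries $W_i$ we have
\begin{equation}\label{telescope}
W_1\cdots W_n-1=\sum_i(W_i-1)+\sum_i(W_1\cdots W_{i-1}-1)(W_i-1).
\end{equation}
Let $\eps:=\max_i|\lan\Psi,W_i\Psi\ran-1|$. Then $\|(W_i-1)\Psi\|^2=\|(W_i^*-1)\Psi\|^2\leq2\eps$, so the expectation value of (\ref{telescope}) has modulus at most $n\eps+\sum_i2(i-1)\eps=n^2\eps$. For $W_i=W_{i,R}(t)$, relations (\ref{main-limit}) and (\ref{gauss-one}) give $\limsup_R\eps=o(t)$. By (\ref{gauss-two}), $\e^{\ii tq}-1=o(t)$.
\end{proof}

Let us relate Definition~\ref{gauss-def} to the electromagnetic field $F$. Let $F(f)$ be the electric flux through the sphere $\{x^0=1/2,\ |\bx|=1\}$, smeared over a thin neighbourhood of it, and let $f_R(x):=R^{-2}f(x/R)$. Decompose $f=f_1+f_2+f_3$, with supports in $x^3>1/8$, $|x^3|<1/4$ and $x^3<-1/8$, respectively. The supports of the $f_i$, of $f_1+f_2$ and of $f_2+f_3$ are admissible. If $F$ is a Wightman field in the vacuum representation, then $F(f_{i,R})$ has zero mean and bounded variance in $\om_0$, by the K\"all\'en-Lehmann representation. Thus $W_{i,R}(t):=\e^{\ii tF(f_{i,R})}$ satisfy (\ref{gauss-one}). Suppose that the mean of the total flux $F(f_R)$ in $\Psi$ tends to $q$. Then (\ref{gauss-two}) holds in each of the following cases:
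\begin{enumerate}
\item The partial fluxes $F(f_{i,R})$ have bounded variance in $\Psi$. This is the setting of \cite{Bu86}, and (\ref{gauss-two}) follows from (\ref{telescope}).
\item Only the total flux has bounded variance in $\Psi$, and $F$ satisfies the canonical Weyl relations, as in external current models. Then the product in (\ref{gauss-two}) equals $\e^{\ii ct^2}\e^{\ii tF(f_R)}$, with $c$ independent of $R$.
\end{enumerate}
For an interacting field the role of the Weyl relations is taken over by the causal factorization of time-ordered exponentials, cf.\ \cite{BF20}:
\begin{equation}
S(f)=S(f_1+f_2)\,S(f_2)^{-1}S(f_2+f_3).
\end{equation}
After scaling and multiplication of the test functions by $t$, the three factors can serve as the $W_{i,R}(t)$. Then (\ref{gauss-one}) is a condition on the vacuum alone, and (\ref{gauss-two}) concerns only the total flux $S(tf_R)$. Thus Corollary~\ref{gauss} excludes the scenario in which a charged sector is covariant because its flux distribution is blurred.

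Finally, we consider the infravacuum property $\pi\circ s\simeq\pi$ of \cite{CD19,BD21}, where the automorphism $s$ adds a cloud of soft massless particles.

\begin{corollary}\label{infra}
Let $\pi,\om_0$ be as in Theorem~\ref{main}, and let $s$ be an automorphism of $\mfa$ which preserves each $\mfa(\mco)$. If $\pi\circ s\simeq\pi$, then for every admissible $K$
\begin{equation}\label{no-tail}
\lim_{R\to\infty}\big\|(\om_0\circ s-\om_0)\res\mfa(K^R)\big\|=0 .
\end{equation}
\end{corollary}

\begin{proof}
If $\om$ is $\pi$-normal, then so is $\om\circ s$. Apply (\ref{main-limit}) to both terms in $\om_0\circ s-\om_0=(\om_0-\om)\circ s+(\om\circ s-\om_0)$.
\end{proof}

A coherent cloud with the usual $|k|^{-3/2}$ singularity over the Fock vacuum violates (\ref{no-tail}). It changes the expectation values of suitable dilated Weyl operators by a phase which survives the limit, cf.\ \cite[Section~2]{Ku98}. Corollary~\ref{infra} shows, in any theory, that no covariant sector absorbs a cloud which remains visible at spacelike infinity in this sense.

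\section{Double commutators and the asymptotic vacuum}\label{sec:vacuum}

From now on $\pi$ is as in Theorem~\ref{main}. We write $\al_g=\mathrm{Ad}\,U(g)$ also on $\mfm$, set $\mfm_\loc:=\bigcup_\mco\mfm(\mco)$ and identify $\bx\in\real^3$ with $(0,\bx)$. The letter $c$ denotes numerical constants. An operator $X\in\mfm$ is \textbf{smooth} if $x\mapsto\al_x(X)$ is smooth in norm. Its derivative at zero in the direction $v$ is denoted by $\partial_vX$, and $\partial_\mu:=\partial_{e_\mu}$. The smooth elements of $\mfm_\loc$ form a Poincar\'e invariant $*$-algebra $\mfs$.

Fix $0\leq\eta\in C_0^\infty(B_1)$ with integral one. For $A\in\mfm$ and $0<\eps\leq1$, the operator
\begin{equation}
A_\eps:=\int\eta(y)\,\al_{\eps y}(A)\,dy
\end{equation}
is smooth, $\|\partial_\mu A_\eps\|\leq c\eps^{-1}\|A\|$, and $A_\eps\to A$ weakly as $\eps\to0$. For a unit vector $\Phi\in D(P^0)$, with vector state $\om_\Phi$, the spectrum condition gives
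\begin{equation}\label{lipschitz}
|\om_\Phi(\al_x(A)-A)|\leq3|x|\,\|P^0\Phi\|\,\|A\| .
\end{equation}

\begin{lemma}\label{double}
Let $X=X^*$ be smooth and let $\Phi\in D(P^0)$ be a unit vector. Then
\begin{equation}
|\om_\Phi(\partial_\mu X)|^2\leq8\,\lan\Phi,P^0\Phi\ran\,\max_\nu\|[X,\partial_\nu X]\|,\qquad\mu=0,\dots,3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $v=e_0\pm e_j$, so that $0\leq v\cdot P\leq2P^0$. The unitary $\e^{\ii sX}$ is smooth and hence preserves $D(v\cdot P)$. On this domain the Duhamel formula gives
\begin{equation}
\e^{-\ii sX}(v\cdot P)\,\e^{\ii sX}=v\cdot P+\int_0^s\e^{-\ii s'X}(\partial_vX)\,\e^{\ii s'X}\,ds'.
\end{equation}
Let $g(s)$ be the expectation value of this operator in $\Phi$. Then $g\geq0$, $g'(0)=\om_\Phi(\partial_vX)$ and $|g''|\leq\|[X,\partial_vX]\|$. Taylor's formula yields $g'(0)^2\leq2g(0)\sup|g''|$, which is the claimed bound for $\partial_vX$. Now take half the sum and half the difference of the two choices of $v$.
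\end{proof}

\begin{proposition}\label{vacuum}
There is a Poincar\'e invariant state $\om_0$ on $\mfm_\loc$ such that $\al_{\bx}(A)\to\om_0(A)1$ weakly as $|\bx|\to\infty$. It satisfies $\om_0(A_\eps)=\om_0(A)$. Moreover, let $A\in\mfm(B_r)$ with $r\geq1$, let $\Phi\in D(P^0)$, and let $\bx_1,\dots,\bx_n$ have mutual distances at least $2$. Then
\begin{equation}\label{rate}
\frac1n\sum_{j=1}^n\big|\lan\Phi,(\al_{\bx_j}(A)-\om_0(A))\Phi\ran\big|\leq c\,r^{3/2}n^{-1/12}\|A\|\,\|\Phi\|\big(\|\Phi\|+\|P^0\Phi\|\big).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $A=A^*$ and $\|A\|=\|\Phi\|=1$. Set $E:=\|P^0\Phi\|$ and $u(\bx):=\om_\Phi(\al_{\bx}(A_\eps))$. For real $f\in C_0^\infty(\real^3)$ let $X:=\int f(\bx)\al_{\bx}(A_\eps)\,d\bx$. By locality, $\al_{\bx}(A_\eps)$ commutes with $\al_{\by}(\partial_\nu A_\eps)$ for $|\bx-\by|>8r$. Therefore
\begin{equation}
\|[X,\partial_\nu X]\|\leq c\eps^{-1}\iint_{|\bx-\by|\leq8r}|f(\bx)f(\by)|\,d\bx\,d\by\leq c\eps^{-1}r^3\|f\|_2^2 .
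\end{equation}
Since $\om_\Phi(\partial_jX)=\int f\,\partial_ju$, Lemma~\ref{double} gives $\|\nabla u\|_2^2\leq cEr^3\eps^{-1}$. By the Sobolev inequality in $\real^3$ \cite[Section~4.5]{Ho}, there is a constant $u_\infty$ such that
\begin{equation}\label{sobolev}
\|u-u_\infty\|_6\leq c\|\nabla u\|_2\leq c\,(Er^3\eps^{-1})^{1/2}.
\end{equation}
As $u$ is Lipschitz continuous, it tends to $u_\infty$ at infinity. By (\ref{lipschitz}), $|u(\bx)-\om_\Phi(\al_{\bx}(A))|\leq3E\eps$. Since $\eps$ is arbitrary, $\om_\Phi(\al_{\bx}(A))$ has a limit as $|\bx|\to\infty$. By polarization and density, $\al_{\bx}(A)$ converges weakly. The limit is central by locality, hence it is a number $\om_0(A)$, and $|u_\infty-\om_0(A)|\leq3E\eps$.

Let $b_j\subset\real^3$ be the open ball of radius $\eps$ around $\bx_j$. These balls are disjoint. By (\ref{lipschitz}), H\"older's inequality and (\ref{sobolev}), the left side of (\ref{rate}) is at most
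\begin{equation}
9E\eps+\frac1{n|b_1|}\int_{\bigcup_jb_j}|u-u_\infty|\leq9E\eps+c\,(n\eps^3)^{-1/6}(Er^3\eps^{-1})^{1/2}.
\end{equation}
The choice $\eps=n^{-1/12}$ gives (\ref{rate}).

Translation invariance of $\om_0$ follows from $\al_{\bx}\al_y=\al_y\al_{\bx}$, and dominated convergence then gives $\om_0(A_\eps)=\om_0(A)$. Given a Lorentz transformation $\Lambda$, let $\bx$ tend to infinity in the subspace of $\real^3$ on which $(\Lambda\bx)^0=0$. Then $\al_{\Lambda\bx}(\al_\Lambda(A))=\al_\Lambda(\al_{\bx}(A))$ implies $\om_0(\al_\Lambda(A))=\om_0(A)$.
\end{proof}

The dimension enters through (\ref{sobolev}). In two space dimensions a field configuration of finite energy may behave like $\sin\log\log|\bx|$ and have no limit.

Let $(\varrho,\hil_0,\Omega)$ be the GNS triple of $\om_0$ on $\mfm_\loc$, and let $U_0$ be the canonical unitary representation of the Poincar\'e group. We do not yet know that $U_0$ is continuous. However, the translations act continuously on the $U_0$-invariant subspace $\hil_s:=\overline{\varrho(\mfs)\Omega}$.

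\begin{lemma}\label{spectrum}
The spectrum of the translations on $\hil_s$ lies in $\overline V_+$. The only translation invariant vectors in $\hil_s$ are the multiples of $\Omega$.
\end{lemma}

\begin{proof}
Let $B\in\mfs$, let $E_0$ be the infimum of the spectrum of $P^0$, and let $\Phi\in D(P^0)$ be a unit vector. The expectation value of $P^0-E_0$ in $\al_{\bx}(B)\Phi$ is non-negative. As $[P^0,B]=-\ii\partial_0B$, it tends to
\begin{equation}
\om_0(B^*B)\,\lan\Phi,(P^0-E_0)\Phi\ran-\ii\,\om_0(B^*\partial_0B)
\end{equation}
for $|\bx|\to\infty$. The first term can be made arbitrarily small by the choice of $\Phi$, so the second is non-negative. Thus the generator of time translations is positive on its core $\varrho(\mfs)\Omega$. Lorentz covariance gives the first claim.

Now let $A\in\mfs$ and $\bar A_n:=\frac1n\sum_{j=1}^n\al_{2je_3}(A)$. We apply (\ref{rate}) to the vector $\al_{\by}(B)\Phi$ and the points $\by+2je_3$. The right side is bounded uniformly in $\by$. Letting $|\by|\to\infty$ and then $n\to\infty$, we obtain $\om_0(B^*\bar A_nB)\to\om_0(A)\om_0(B^*B)$. By polarization, $\varrho(\bar A_n)\Omega\to\om_0(A)\Omega$ weakly in $\hil_s$. If $\Omega'\in\hil_s$ is invariant and orthogonal to $\Omega$, then $\lan\Omega',\varrho(A)\Omega\ran=\lan\Omega',\varrho(\bar A_n)\Omega\ran\to0$. Hence $\Omega'=0$.
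\end{proof}

\section{Rigidity of almost invariant measures}\label{sec:criterion}

This section is purely measure theoretic. Let $\Gamma$ be the free group on two generators $a,b$, with word length $|\ga|$, and let $\Sigma:=\{a^{\pm1},b^{\pm1}\}$. Define a probability measure on $\Gamma$ by $p(1):=1/2$ and $p(s):=1/8$ for $s\in\Sigma$, and let $p_k$ be its $k$-th convolution power. For any unitary representation $V$ of $\Gamma$, the operator $V(p):=\sum_\ga p(\ga)V(\ga)$ satisfies
\begin{equation}\label{dirichlet}
0\leq V(p)\leq1,\qquad\lan\xi,(1-V(p))\xi\ran=\frac1{16}\sum_{s\in\Sigma}\|V(s)\xi-\xi\|^2 .
\end{equation}

On the compact space $\mcX:=[-1,1]^{\Gamma\times\nat_0}$ we have an action of $\Gamma$, a commuting shift $\sigma$, and an averaging operator $T$ on functions:
\begin{equation}
(\ga w)_{\ga',j}:=w_{\ga^{-1}\ga',j},\qquad(\sigma w)_{\ga,j}:=w_{\ga,j+1},\qquad Tf:=\sum_\ga p(\ga)\,f\circ\ga^{-1}.
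\end{equation}
Let $\mcF_{m,n}$ be the $\sigma$-algebra generated by the coordinates $w_{\ga,j}$ with $|\ga|\leq m$ and $j<n$. Let $\mcF$ be generated by all the coordinates $w_{\ga,0}$. We write $\mu(f):=\int f\,d\mu$ and use the total variation norm for measures.

\begin{theorem}\label{criterion}
Let $\mu,\mu_0$ be Borel probability measures on $\mcX$. Suppose that, for some $\delta\geq 0$, $M,N>0$ and $0<\ka<1$, the following conditions are satisfied:
\begin{enumerate}
\item $\|s\mu-\mu\|\leq\delta$ for $s\in\Sigma$.
\item $\mu_0$ is $\Gamma$-invariant, and $\|Tf\|\leq\ka\|f\|$ for all $f\in L^2(\mu_0)$ with $\mu_0(f)=0$.
\item For all $m,n$ and $G\in\mcF_{m,1}$,
\begin{equation}
\frac1n\sum_{j=0}^{n-1}\mu(\sigma^{-j}G)\leq\mu_0(G)+M\e^{Nm}n^{-1/12}.
\end{equation}
\item For all $k,m,n$, all $G\in\mcF_{m,n}$ and $0\leq j<n$,
\begin{equation}
\big|\mu(T^k1_G)-\mu(T^k1_{\sigma^{-j}G})\big|\leq M\e^{Nm}n^2\ka^k .
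\end{equation}
\end{enumerate}
Then $\|(\mu-\mu_0)\res\mcF\|\leq C\delta^{1/2}$, where $C$ depends only on $N$ and $\ka$.
\end{theorem}

It is essential that $C$ is independent of $M$. In the application, $M$ will depend on the size of the localization region of an observable.

\begin{proof}
Choose positive integers $L\leq L'$ with $\ka^L\leq\e^{-2}$ and $\ka^{L'}\leq\e^{-50NL-25}$, and set $\beta:=1/(8L')$. These numbers depend only on $N$ and $\ka$.

\medskip\noindent\emph{Step 1: A capacity.} Let $\nu$ be a convex combination of all the measures $\ga\mu$, with strictly positive weights. The formula $V(\ga)f:=(d\ga\nu/d\nu)^{1/2}f\circ\ga^{-1}$ defines a positivity preserving unitary representation on $L^2(\nu)$. Let $\xi:=(d\mu/d\nu)^{1/2}$, so that $V(\ga)\xi=(d\ga\mu/d\nu)^{1/2}$. Since $(\sqrt x-\sqrt y)^2\leq|x-y|$, condition~1 gives $\|V(s)\xi-\xi\|^2\leq\delta$. Let $\mcE$ be the spectral projection of $V(p)$ for the interval $[\e^{-\beta},1]$. By (\ref{dirichlet}),
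\begin{equation}\label{small-part}
\|(1-\mcE)\xi\|^2\leq\frac{\delta}{4(1-\e^{-\beta})}.
\end{equation}
For a Borel set $G$ we define
\begin{equation}
\mathrm{cap}(G):=\sup\{\,\|\mcE1_F\xi\| \,|\, F\subset G\text{ Borel}\,\}.
\end{equation}
This set function is monotone and finitely subadditive, and $\mathrm{cap}(G)\leq\mu(G)^{1/2}$. For $F\subset G$ and any $k$ we have
\begin{align}
\e^{-\beta k}\|\mcE1_F\xi\|^2&\leq\lan1_F\xi,V(p)^k1_F\xi\ran\leq\lan1_G\xi,V(p)^k1_G\xi\ran\nonumber\\
&=\sum_\ga p_k(\ga)\lan1_{G\cap\ga G}\,\xi,V(\ga)\xi\ran\leq\sum_\ga p_k(\ga)\,\mu(G\cap\ga G)^{1/2}.
\end{align}
By the Cauchy-Schwarz inequality, this implies
\begin{equation}\label{cap-bound}
\mathrm{cap}(G)^4\leq\e^{2\beta k}\int_GT^k1_G\,d\mu .
\end{equation}

\medskip\noindent\emph{Step 2: Very rare events have small capacity.} Let $t\in\nat$ and $G\in\mcF_{m,1}$, with $m\leq2Lt$ and $\mu_0(G)\leq\e^{-t}$. We claim that
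\begin{equation}\label{very-rare}
\mathrm{cap}(G)\leq M'\e^{-t/16},
\end{equation}
where $M'$ depends only on $M$. Set
\begin{equation}
n:=\big\lceil\e^{12(2NL+1)t}\big\rceil,\qquad D:=\frac1n\sum_{j=0}^{n-1}1_G\circ\sigma^j,\qquad F:=G\cap\{D\leq\e^{-t/2}\}\in\mcF_{m,n}.
\end{equation}
Condition~3 gives $\mu(D)\leq(1+M)\e^{-t}$. By Markov's inequality,
\begin{equation}\label{markov}
\mathrm{cap}(G\setminus F)^2\leq\mu(G\setminus F)\leq(1+M)\e^{-t/2}.
\end{equation}
Next, we have the pointwise bound
\begin{equation}\label{counting}
\frac1n\sum_{j=0}^{n-1}1_F\circ\sigma^j\leq\e^{-t/2}.
\end{equation}
Indeed, fix $w$ and let $j_0$ be the first index below $n$ with $\sigma^{j_0}w\in F$, if there is one. Every index $j$ contributing to the sum lies in $[j_0,j_0+n)$ and satisfies $\sigma^jw\in G$. So there are at most $nD(\sigma^{j_0}w)\leq n\e^{-t/2}$ such indices.

For $k:=L't$ we have $\e^{Nm}n^2\ka^k\leq4\e^{(50NL+24)t}\ka^{L't}\leq4\e^{-t}$. Averaging condition~4 over $j$ and using (\ref{counting}), we obtain $\mu(T^k1_F)\leq(1+4M)\e^{-t/2}$. Now (\ref{cap-bound}) gives $\mathrm{cap}(F)^4\leq(1+4M)\e^{-t/4}$. Together with (\ref{markov}), this proves (\ref{very-rare}).

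\medskip\noindent\emph{Step 3: Removing the restriction on $m$.} Let $t\in\nat$ and $G\in\mcF_{m,1}$, with $\mu_0(G)\leq\e^{-t}$ and $m$ arbitrary. Define
\begin{equation}
G':=\{\,T^{Lt}1_G>2\e^{-t}\,\}\in\mcF_{m+Lt,1}.
\end{equation}
On $G'$ we have $T^{Lt}(1_G-\mu_0(G))>\e^{-t}$. Hence condition~2 and Chebyshev's inequality give $\mu_0(G')\leq\e^{2t}\ka^{2Lt}\leq\e^{-2t}$. On the other hand, (\ref{cap-bound}) with $k=Lt$ yields $\mathrm{cap}(G\setminus G')^4\leq2\e^{2\beta Lt-t}\leq 2\e^{-3t/4}$. Thus
\begin{equation}
\mathrm{cap}(G)\leq\mathrm{cap}(G')+2\e^{-t/8}.
\end{equation}
We iterate this construction, starting from $G_0:=G$. With $t_i:=2^it$, it produces sets $G_i\in\mcF_{m_i,1}$ such that $\mu_0(G_i)\leq\e^{-t_i}$ and $m_i\leq m+Lt_i$. For large $i$ we have $m_i\leq2Lt_i$, so $\mathrm{cap}(G_i)\to0$ by Step~2. Consequently,
\begin{equation}\label{uniform}
\mathrm{cap}(G)\leq2\sum_{i=0}^\infty\e^{-2^it/8}.
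\end{equation}
This bound is independent of $m$ and tends to zero as $t\to\infty$.

Let $Z\in\mcF$ with $\mu_0(Z)=0$. We can approximate $Z$, in the measure $\mu+\mu_0$, by sets $G\in\bigcup_m\mcF_{m,1}$. As $\mathrm{cap}(Z)\leq\mathrm{cap}(G)+\mu(Z\setminus G)^{1/2}$, estimate (\ref{uniform}) gives $\mathrm{cap}(Z)=0$. Hence $\mu(Z)=\lan1_Z\xi,(1-\mcE)\xi\ran\leq\mu(Z)^{1/2}\|(1-\mcE)\xi\|$. By (\ref{small-part}), we conclude that $\mu(Z)\leq C\delta$.

\medskip\noindent\emph{Step 4: The absolutely continuous part.} On $\mcF$ we write $\mu=g^2\mu_0+\mu_{\mathrm{sing}}$, where $g\geq0$ and $\mu_{\mathrm{sing}}$ is singular with respect to $\mu_0$. By Step~3, $\|\mu_{\mathrm{sing}}\|\leq C\delta$. Since $\mu_0$ and $\mcF$ are invariant, the absolutely continuous part of $s\mu$ is $(g\circ s^{-1})^2\mu_0$. Thus, with norms taken with respect to $\mu_0$,
\begin{equation}
\|g\circ s^{-1}-g\|_2^2\leq\|(g\circ s^{-1})^2-g^2\|_1\leq\delta .
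\end{equation}
By (\ref{dirichlet}) and condition~2, $\|g-\mu_0(g)\|_2^2\leq\delta/(4(1-\ka))$. As $\|g\|_2^2=1-\|\mu_{\mathrm{sing}}\|$, we get
\begin{equation}
\tfrac12\|g-1\|_2^2\leq1-\mu_0(g)\leq1-\mu_0(g)^2=\|\mu_{\mathrm{sing}}\|+\|g-\mu_0(g)\|_2^2\leq C\delta .
\end{equation}
The theorem follows from $\|g^2-1\|_1\leq2\|g-1\|_2$ and $\|\mu_{\mathrm{sing}}\|\leq\min(1,C\delta)$.
\end{proof}

\section{Normality on spacelike cones}\label{sec:cones}

We will apply Theorem~\ref{criterion} to the joint distribution of the boosted and translated copies of one observable. Let $H\cong SO_0(2,1)$ be the group of Lorentz transformations fixing $e_3$. With $x_\perp:=(x^1,x^2)$ and $\tau(x):=((x^0)^2-|x_\perp|^2)^{1/2}$, we introduce the $H$-invariant regions
\begin{equation}
\mcV:=\{\,x \,|\, x^0>|x_\perp|\,\},\qquad\mcT_R:=\{\,x\in\mcV \,|\, x^3>\tau(x)+R\,\},\quad R\geq0 .
\end{equation}
The reversed Cauchy-Schwarz inequality in three-dimensional Minkowski space gives
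\begin{equation}\label{interval}
(x-y)\cdot(x-y)\leq(\tau(x)-\tau(y))^2-(x^3-y^3)^2,\qquad x,y\in\mcV .
\end{equation}
Let $\Lambda_\theta$ be the boost of rapidity $\theta$ along the $x^3$-axis. The following lemma will provide condition~1.

\begin{lemma}\label{tail}
For any normal states $\om,\om'$ on $\mfm$ we have $\|(\om-\om')\res\mfm(\mcT_R)\|\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $X=X^*$ belong to $\bigcap_R\mfm(\mcT_R)$. By (\ref{interval}), $\mcT_{2r}$ is spacelike to $\mcV\cap B_r$. Hence $X$ commutes with $\mfm(\mcV)$. Let $\theta>0$ and $y\in\real^4$. For $x\in\mcT_R$ we have
\begin{equation}
(\Lambda_\theta x+y)^0>|x_\perp|+R\sinh\theta-|y| ,
\end{equation}
so $\Lambda_\theta\mcT_R+y\subset\mcV$ as soon as $R\sinh\theta\geq2|y|$. Thus $X$ commutes with $\al_y\al_{\Lambda_\theta}(X)$. In the limit $\theta\to0$ we obtain $[X,\al_y(X)]=0$ for all $y$, and therefore $[X_\eps,\partial_\nu X_\eps]=0$. By Lemma~\ref{double}, $X_\eps$ is translation invariant, and so is $X$. Hence $X$ commutes with $\mfm(\mcV+y)$ for all $y$, that is, with $\mfm$. We have shown that $\bigcap_R\mfm(\mcT_R)=\mathbb C1$.

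If the lemma failed, there would be $X_R$ in the unit ball of $\mfm(\mcT_R)$ with $(\om-\om')(X_R)$ bounded away from zero. This is impossible, as every $\sigma$-weak limit point of the $X_R$ is a multiple of the identity.
\end{proof}

We now fix a unit G\aa rding vector $\Psi$ of $U$ and set $\om:=\om_\Psi$. For $h\in H$ define $\la(h)\geq1$ by $\cosh\log\la(h)=e_0\cdot he_0$. For $r\geq1$ let
\begin{equation}
\mcV_r:=\{\,x\in B_r \,|\, x^0-|x_\perp|>1/r\,\}.
\end{equation}
The next lemma will provide condition~4. It says that expectation values of strongly boosted observables are insensitive to translations along $e_3$.

\begin{lemma}\label{boosted}
There is a constant $C_\Psi$ such that, for all $r\geq1$, $Y\in\mfm(\mcV_r)$, $h\in H$ and $z\geq0$,
\begin{equation}
\big|\om\big(\al_h(\al_{ze_3}(Y)-Y)\big)\big|\leq C_\Psi(1+z)\,r\,\la(h)^{-1/8}\|Y\| .
\end{equation}
\end{lemma}

\begin{proof}
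We may assume $Y=Y^*$ and $\|Y\|=1$. Let $k_\theta$ be the rotation by the angle $\theta$ around the $x^3$-axis. Set $\la:=\la(h)$, $\eps:=\la^{-1/8}$ and
\begin{equation}
X:=\frac1\eps\int_0^\eps\big(\al_{k_\theta h}(Y)\big)_\eps\,d\theta .
\end{equation}
The integrand is localized in $k_\theta h\mcV_r+B_1$. By Lemma~\ref{copies}, two such regions are spacelike separated if $|\theta-\theta'|\geq20r^2\la^{-1/2}$. Hence
\begin{equation}
\|[X,\partial_\nu X]\|\leq c\,\eps^{-2}r^2\la^{-1/2}.
\end{equation}
Applying Lemma~\ref{double} to $\al_{z'e_3}(X)$ and integrating over $z'\in[0,z]$, we obtain
\begin{equation}
|\om(\al_{ze_3}(X)-X)|\leq C_\Psi\,z\,r\,\eps^{-1}\la^{-1/4}=C_\Psi\,z\,r\,\la^{-1/8}.
\end{equation}
Translations along $e_3$ commute with $H$. So $\al_{z'e_3}(X)$ is an average of images of $\al_h\al_{z'e_3}(Y)$ under translations and rotations of size at most $\eps$. As $\Psi$ is a G\aa rding vector, the expectation values of these two operators differ by at most $C_\Psi\eps$. Using this for $z'=0$ and $z'=z$ completes the proof.
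\end{proof}

Let $K\subset\mcT_0$ be compact and let $K_1\subset\mcT_0$ be a compact neighbourhood of $K$. By homogeneity, there is $c_0>0$ such that $K_1^R\subset\mcT_{c_0R}$ for all $R>0$. We realize $\Gamma$ as the subgroup of $H$ which Lemma~\ref{free-group} associates with $K_1$. Its generators are boosts of some rapidity $\chi$. We set
\begin{equation}
\delta(R):=\max_{s\in\Sigma}\big\|(\om\circ\al_s-\om)\res\mfm(\mcT_{c_0R})\big\| .
\end{equation}

\begin{proposition}\label{estimate}
There is a constant $C$ such that, for all $R\geq1$, all open bounded $\mco\subset K^R$ and all $A\in\mfm(\mco)$,
\begin{equation}
|\om(A)-\om_0(A)|\leq C\,\delta(R)^{1/2}\|A\| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $A=A^*$ and $\|A\|\leq1$. We have $\om(A_\eps)\to\om(A)$, $\om_0(A_\eps)=\om_0(A)$, and $K^R+B_\eps\subset K_1^R$ for small $\eps$. It therefore suffices to treat smooth $A\in\mfm(\mco)$ with $\mco\subset K_1^R$. Choose $r_0\geq1$ with $\mco\subset B_{r_0}$, and set
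\begin{equation}
z:=3r_0,\qquad A_{\ga,j}:=\al_\ga\al_{jze_3}(A),\qquad\ga\in\Gamma,\ j\in\nat_0 .
\end{equation}
These operators belong to $\mfs\cap\mfm(\mcT_{c_0R})$ and commute with each other. For different $j$ this follows from (\ref{interval}), and for equal $j$ from Lemma~\ref{free-group}. Their joint functional calculus is a $*$-homomorphism $\iota:C(\mcX)\to\mfm(\mcT_{c_0R})$, with values in the norm closure of $\mfs$, such that
\begin{equation}
\iota(w_{\ga,j})=A_{\ga,j},\qquad\al_\ga(\iota(f))=\iota(f\circ\ga^{-1}),\qquad\al_{ze_3}(\iota(f))=\iota(f\circ\sigma).
\end{equation}
Let $\mu:=\om\circ\iota$ and $\mu_0:=\om_0\circ\iota$. We check the four conditions of Theorem~\ref{criterion}.

Condition~1 holds with $\delta=\delta(R)$. The map $f\mapsto\varrho(\iota(f))\Omega$ extends to an isometry $L^2(\mu_0)\to\hil_s$, which sends $1$ to $\Omega$ and intertwines $T$ with $U_0(p)$. Thus condition~2 follows from Lemma~\ref{gap}.

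For the remaining conditions, let $f$ be a continuous, $\mcF_{m,n}$-measurable function with $|f|\leq1$. The operator $\iota(f)$ is localized in the set of points $y=\ga x+jze_3$, where $x\in\mco$, $|\ga|\leq m$ and $j<n$. These points satisfy
\begin{equation}
|y|\leq4r_0n\e^{\chi m},\qquad y^0-|y_\perp|\geq\frac{\tau(x)^2}{2|y|},
\end{equation}
and $\tau$ is bounded away from zero on $\mco$. Hence $\iota(f)\in\mfm(\mcV_r)$ for $r=M_0n\e^{\chi m}$, with $M_0$ depending only on $\mco$. Lemmas~\ref{boosted} and \ref{free-group} now give, for $j<n$,
\begin{equation}\label{check-four}
\big|\mu(T^kf)-\mu(T^k(f\circ\sigma^j))\big|\leq C_\Psi(1+nz)\,r\sum_\ga p_k(\ga)\la(\ga)^{-1/8}\leq M\e^{\chi m}n^2\ka_1^k .
\end{equation}
If $f$ is $\mcF_{m,1}$-measurable, we can take $r=M_0\e^{\chi m}$. Then (\ref{rate}), applied to the points $jze_3$, gives for all $n$
\begin{equation}\label{check-three}
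\Big|\frac1n\sum_{j=0}^{n-1}\mu(f\circ\sigma^j)-\mu_0(f)\Big|\leq M\e^{3\chi m/2}n^{-1/12}.
\end{equation}
Estimates (\ref{check-four}) and (\ref{check-three}) bound the total variation of signed measures on finite-dimensional cubes. So they extend to characteristic functions, and conditions~3 and 4 follow.

The constants $N=3\chi/2$ and $\ka=\max(\ka_1,\ka_2)$, with $\ka_1,\ka_2$ from the Appendix, do not depend on $A$, $\mco$ or $R$. Since $\om(A)-\om_0(A)=(\mu-\mu_0)(w_{1,0})$, Theorem~\ref{criterion} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We regard $\om_0$ also as a state on $\mfa$, by composition with $\pi$.

(a) The state $\om_0$ and the set of normal states are Lorentz invariant, so we may replace $K$ by any Lorentz transform. After a rotation, $x^0+x^3>0$ on $K$. For large $\theta$, the points of $\Lambda_\theta K$ lie in $\mcV$ and have $x^3>0$. Being spacelike, they lie in $\mcT_0$. We may thus assume $K\subset\mcT_0$. Lemma~\ref{tail} gives $\delta(R)\to0$, so (\ref{main-limit}) holds for $\om_\Psi$ by Proposition~\ref{estimate}. By Lemma~\ref{tail} again, it holds for all normal states. The convergence is uniform on the unit balls of all $\mfm(\mco)$ with $\mco\subset K^R$.

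(b) By translation covariance we may assume $\mcC=\bigcup_{\la>0}\la\mco$. Let $K:=\overline\mco$ and $v\in\mco$. By convexity, $\mcC+tv\subset K^t$ for $t>0$. The cones $\mcC_s:=\mcC-sv$, $s\geq 0$, are increasing, and every bounded set lies in one of them. By part (a) and the Kaplansky density theorem, $\om'\circ\al_{tv}$ converges in norm on $\mfm(\mcC_s)$ as $t\to\infty$, for every normal state $\om'$. Hence $\om_0$ has consistent, translation invariant normal extensions to the algebras $\mfm(\mcC_s)$, and
\begin{equation}\label{weak-cone}
\al_{tv}(X)\to\om_0(X)1\quad\text{weakly, for all }X\in\mfm(\mcC_s).
\end{equation}
In particular, $\om_0(B^*\,\cdot\,B)$ is normal on $\mfm(\mcC)$ for every $B\in\mfm_\loc$. So $\varrho$ extends to a normal representation of $\mfm(\mcC)$.

This extension is faithful. Indeed, let $X\in\mfm(\mcC)$ with $\om_0(X^*X)=0$, and let $\Pi$ be the support projection of $\om_0$ in $\mfm(\mcC_1)$. For small $x$ we have $\mcC+x\subset\mcC_1$, hence $\al_x(X)\Pi=0$ and $XU(-x)\Pi=0$. By the spectrum condition and analyticity, the last equality holds for all $x$. Thus $X\al_{tv}(\Pi)=0$, and (\ref{weak-cone}) gives $X=0$.

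Since $\varrho$ is normal on the local algebras, $\Omega$ is cyclic for $\pi_0:=\varrho\circ\pi$, the representation $U_0$ is continuous, and $\hil_s=\hil_0$. By Lemma~\ref{spectrum}, $U_0$ satisfies the spectrum condition and $\Omega$ is its only translation invariant vector, up to a factor. These properties imply that $\pi_0$ is irreducible \cite[Chapter~4]{Ar}. So $\om_0$ is a vacuum state, and the isomorphism $\varrho:\mfm(\mcC)\to\pi_0(\mfa(\mcC))''$ gives the quasi-equivalence. The state is unique, because (a) and translation invariance force $\om_0(A)=\lim_t\om(\al_{tv}(A))$ for local $A$.

Finally, let $\pi$ be irreducible and let $\Phi\neq0$ have bounded energy. Suppose $\Phi'$ is orthogonal to $\mfm(\mcC)\Phi$. For $A\in\mfm_\loc$, the function $x\mapsto\lan\Phi',\al_x(A)\Phi\ran$ vanishes on an open set. It is the boundary value of a function analytic in the forward tube, so it vanishes identically, and $\Phi'=0$. Hence $\Phi$ is cyclic for $\mfm(\mcC)$. It is also separating, as $-\mcC$ is a spacelike cone which is spacelike to $\mcC$. The same argument applies to $\Omega$ and $\pi_0$. An isomorphism between von Neumann algebras with cyclic and separating vectors is unitarily implemented \cite[Theorem~7.2.9]{KR}, which concludes the proof.
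\end{proof}

\appendix
\section{Technical lemmas}

\begin{lemma}\label{free-group}
Let $K_1\subset\mcT_0$ be compact. Let $a,b\in H$ be the boosts of rapidity $\chi$ along the $x^1$-axis and the $x^2$-axis. For sufficiently large $\chi$ they generate a free group $\Gamma$, and the sets $\ga\bigcup_{\la>0}\la K_1$, $\ga\in\Gamma$, are mutually spacelike. Moreover, for some $C$ and $\ka_1<1$,
\begin{equation}\label{escape}
\sum_\ga p_k(\ga)\la(\ga)^{-1/8}\leq C\ka_1^k .
\end{equation}
\end{lemma}

\begin{proof}
The orbit $He_0$ is a hyperbolic plane, with distance given by $\cosh d(u,u')=u\cdot u'$. For $s\in\Sigma$ let $D_s:=\{u \,|\, d(u,se_0)\leq d(u,e_0)\}$. These four sets are described by $\pm u^1/u^0\geq\tanh(\chi/2)$ and $\pm u^2/u^0\geq\tanh(\chi/2)$. They do not contain $e_0$, and they are disjoint if $\tanh(\chi/2)>2^{-1/2}$. The generator $s$ maps the complement of $D_{s^{-1}}$ into $D_s$. By induction, a reduced word $\ga$ with first letter $s$ maps $e_0$ into $D_s$. So $\Gamma$ is free, and $d(e_0,\ga e_0)\geq\chi/2$ for $\ga\neq1$.

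For $x\in K_1$ let $\hat x:=(x-x^3e_3)/\tau(x)$. These points range over a compact subset of $He_0$. Hence, for large $\chi$, all $x,y\in K_1$ and $\ga\neq1$,
\begin{equation}
x\cdot\ga y=\tau(x)\tau(y)\cosh d(\hat x,\ga\hat y)-x^3y^3>0 .
\end{equation}
As $x$ and $y$ are spacelike, so is $\la x-\la'\ga y$ for all $\la,\la'>0$.

The orbit $\Gamma e_0$ is $\chi/2$-separated, and a hyperbolic disc of radius $\rho$ has area at most $\pi\e^\rho$. Since $\log\la(\ga)=d(e_0,\ga e_0)$, at most $Ct$ elements of $\Gamma$ satisfy $\la(\ga)\leq t$. By Kesten's theorem \cite{Ke59}, convolution with $p$ on $\ell^2(\Gamma)$ has norm $\ka_0<1$, so $p_k(\ga)\leq\ka_0^k$. The left side of (\ref{escape}) is thus at most $Ct\ka_0^k+t^{-1/8}$. Choosing $t=\ka_0^{-8k/9}$ gives the claim with $\ka_1=\ka_0^{1/9}$.
\end{proof}

\begin{lemma}\label{gap}
For $\Gamma$ as in Lemma~\ref{free-group}, the norm $\ka_2$ of $U_0(p)$ on the orthogonal complement of $\Omega$ in $\hil_s$ is smaller than one.
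\end{lemma}

\begin{proof}
Otherwise, by (\ref{dirichlet}), this subspace contains unit vectors $\Phi_n$ with $\|U_0(s)\Phi_n-\Phi_n\|\to0$ for $s\in\Sigma$. By Lemma~\ref{spectrum}, their energy-momentum spectral measures live on $\overline V_+\setminus\{0\}$. We map them to the closed unit ball of velocities, on which the Lorentz group acts continuously. Any weak limit point of the resulting measures is a probability measure invariant under $a$ and $b$. Under the iteration of $a$, every velocity except $(-1,0,0)$ tends to $(1,0,0)$. So the limit measure is concentrated on $(\pm1,0,0)$. By invariance under $b$ it is also concentrated on $(0,\pm1,0)$, which is a contradiction.
\end{proof}

\begin{lemma}\label{copies}
Let $h\in H$, $r\geq1$ and $20r^2\la(h)^{-1/2}\leq|\theta-\theta'|\leq1$. Then $k_\theta h\mcV_r+B_1$ and $k_{\theta'}h\mcV_r+B_1$ are spacelike separated.
\end{lemma}

\begin{proof}
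The sets $\mcV_r$ and $B_1$ are invariant under the rotations $k_\theta$. By the Cartan decomposition of $H$, we may therefore assume that $h$ is the boost along the $x^1$-axis which multiplies $x^0+x^1$ by $\la:=\la(h)$. It suffices to show that the projections of the two regions to the $(x^0,x^1,x^2)$-space are spacelike separated. Let $\ell_\theta:=(1,\cos\theta,\sin\theta)$. A point in the projection of the first region has the form
\begin{equation}
t\ell_\theta+y,\qquad\frac\la{2r}\leq t\leq\la r,\qquad|y|\leq2r,
\end{equation}
and similarly for the second. The Minkowski square of the difference of two such points is at most
\begin{equation}
-2tt'\big(1-\cos(\theta-\theta')\big)+16\sqrt2\,\la r^2+16r^2\leq-\frac{\la^2(\theta-\theta')^2}{10r^2}+39\la r^2<0,
\end{equation}
where we used $1-\cos\vartheta\geq\vartheta^2/5$ for $|\vartheta|\leq1$.
\end{proof}

\end{document}
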